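\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{\,\mathrm{d}}
\newcommand{\tr}[1]{\underline{#1}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title[Convergence to Wagner's model]{Convergence to Wagner's model for water entry and drop impact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wagner's model replaces the impact of a liquid on a nearly parallel solid by a thin obstacle problem in a half-space. It has been the standard description of slamming since 1932, but beyond the self-similar wedge its derivation from the Euler equations has remained formal. We prove that every classical irrotational impact flow converges to Wagner's solution as the deadrise angle tends to zero. This holds in any dimension, without symmetry, and without any bound on the shape or the speed of the splash jets. For blunt impact we obtain an algebraic rate at small times and the law $\sqrt{3t}$ for the contact radius of a sphere. For a drop hitting a wall we also determine the impulse and show that the splash takes half of the energy. The proof rests on two one-sided bounds for the velocity potential and on a relative energy estimate. The results are a priori estimates: we do not construct the flows.
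\end{abstract}

\maketitle

\section{Introduction}

When gravity and surface tension are neglected, the irrotational motion of an ideal liquid which occupies a region $\Omega_t\subset\R^d$ and meets a fixed solid is governed by the system
\begin{equation}\label{eq:euler}
\left\{
\begin{array}{ll}
\Delta\Phi=0,\quad \partial_t\Phi+\frac12|\nabla\Phi|^2+p=0 & \text{in }\Omega_t,\\[2pt]
p=0,\quad \text{normal speed}=\partial_\nu\Phi & \text{on the free surface},\\[2pt]
\partial_\nu\Phi=0 & \text{on the wetted part of the solid}.
\end{array}\right.
\end{equation}
Here $\nabla\Phi$ is the velocity, $p$ is the pressure, and the density is one. We write $d=n+1\geq2$ and $X=(x,z)\in\R^n\times\R$. We denote by $e$ the unit vector of the $z$ axis and by $H$ the half-space $\{z<0\}$. The solid is the complement of
\[
D=\{z<f(x)\},\qquad f:\R^n\to[0,\infty)\ \text{Lipschitz}.
\]
At $t=0$ the liquid moves towards it with unit speed, so that $\Phi(0,X)=z$. We consider the two classical configurations:
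\begin{enumerate}
\item \emph{water entry}, where $\Omega_0=H$; in the frame of the water, this is a hull or a float penetrating a calm sea at constant speed;
\item \emph{drop impact}, where $f=0$ and $\Omega_0$ is a bounded open subset of $H$.
\end{enumerate}
In both cases one expects the free surface to overturn at once and to eject thin, fast jets along the solid.

\subsection{Impact flows}

The departure from uniform motion is described by the potential
\[
\varphi=\Phi-z+\frac t2 .
\]
Its energy, and the momentum lost by the liquid, are
\[
E(t)=\frac12\int_{\Omega_t}|\nabla\varphi|^2\ed X,\qquad
I(t)=-\int_{\R^n}\Big(\int_\R \mathbf 1_{\Omega_t}\,\partial_z\varphi\ed z\Big)\ed x .
\]
We call $E$ the relative energy and $I$ the impulse. Since $E-I$ is the integral of $\frac12(|\nabla\Phi|^2-1)$, conservation of energy in the frame of the solid reads $E=I$.

We state \eqref{eq:euler} in a form which puts no restriction on the geometry of the free surface.

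\begin{definition}[Impact flow]\label{def:flow}
Let $Q$ be a relatively open subset of $[0,t_*]\times D$ with sections $\Omega_t$, and let $\Sigma$ be its boundary in $[0,t_*]\times D$. Let $\Phi$ be continuous on $Q$ and equal to $z$ at $t=0$. Suppose that for $t>0$ it is the restriction of a $C^1$ function defined near $\overline Q\cap\{t>0\}$. We call $(Q,\Phi)$ an impact flow if the following holds for all $t\in(0,t_*]$.
\begin{enumerate}
\item[(i)] $\Phi(t,\cdot)$ is harmonic in $\Omega_t$, and for every compactly supported Lipschitz function $\zeta(\tau,X)$,
\begin{equation}\label{eq:mass}
\int_{\Omega_t}\zeta(t)-\int_{\Omega_0}\zeta(0)=\int_0^t\!\!\int_{\Omega_\tau}(\partial_\tau\zeta+\nabla\Phi\cdot\nabla\zeta).
\end{equation}
\item[(ii)] The pressure $p=-\partial_t\Phi-\frac12|\nabla\Phi|^2$ vanishes on $\Sigma$, and tends to zero as $|X|\to\infty$ in $\Omega_t$.
\item[(iii)] The free surface is material. That is, for $(t,X)\in\Sigma$ there is a continuous curve $Y:[0,t]\to\R^d$ with $Y(0)\in\partial\Omega_0$ and $Y(t)=X$, such that $(\tau,Y(\tau))\in\overline\Sigma$ and $\dot Y=\nabla\Phi(\tau,Y)$ for $\tau>0$, and $\Phi(\tau,Y(\tau))\to Y(0)\cdot e$ as $\tau\to0$.
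\item[(iv)] $E$ is bounded and $E\leq I$. For drop impact, $|\Omega_t|=|\Omega_0|$. For water entry, there is a constant $N$ independent of $t$ such that
\begin{equation}\label{eq:far}
\begin{gathered}
\varphi_-+\mathbf 1_H\,\varphi_+\leq N|X|^{-n}\quad\text{in }\Omega_t\cap\{|X|\geq N\},\\
\int_{\Omega_t\cap\{z>0\}}|\nabla\varphi|\ed X+\int_{\R^n}|\varphi(t,x,0)|\ed x\leq N .
\end{gathered}
\end{equation}
\end{enumerate}
\end{definition}

Here $\varphi_\pm=\max(\pm\varphi,0)$. Identity \eqref{eq:mass} contains the two kinematic conditions of \eqref{eq:euler}. Condition \eqref{eq:far} is a weak form of the usual dipole far field. For water entry, (i)--(iii) imply $H\subset\Omega_t$ (Lemma \ref{lem:max}), so that $\varphi(t,x,0)$ is defined.

The jets may be infinitely long, and the velocity may be unbounded both at infinity and as $t\to0$. None of our estimates depends on $N$ or on any norm of the solution. As is customary in this theory, vortex sheets, cavitation and detachment from the solid are excluded.

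\subsection{Wagner's model}

The deadrise angle is the angle between the solid and the undisturbed surface. It is small when the initial gap between them has the form $\eps g_0^\eps(x)$ with $\eps\ll1$. Let $B_R$ and $B'_R$ be the centred balls of $\R^d$ and $\R^n$. We consider families of configurations with the following properties.
\begin{enumerate}
\item[(G1)] For water entry, $f=\eps g_0^\eps$, and the Lipschitz constant of $f$ is bounded independently of $\eps$. For drop impact, $\Omega_0\subset\{z<-\eps g_0^\eps(x)\}$, and the two sets coincide in any given ball once $\eps$ is small.
\item[(G2)] The functions $g_0^\eps:\R^n\to[0,\infty]$ converge locally uniformly to a continuous function $g_0$. For every $M$ there is $R_M$ such that $g_0^\eps>M$ outside $B'_{R_M}$ once $\eps$ is small.
\end{enumerate}
The natural time scale is $t=\eps s$. Since the free surface is not a graph, we measure the remaining gap by the total length of vacuum on a vertical segment:
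\[
g^\eps(s,x)=\frac1\eps\,\big|\{z\in(-1,f(x)) : (x,z)\notin\Omega_{\eps s}\}\big| .
\]

Wagner \cite{wagner} discards the jets, linearizes the boundary conditions and transfers them to the plane $z=0$. On an unknown contact set the liquid follows the solid, and elsewhere $\varphi=0$. The contact set is then fixed by requiring the gap to close on its boundary. Korobkin \cite{korobkin} and Howison, Ockendon and Wilson \cite{how} recast these rules as a variational inequality for the displacement potential $W=-\int_0^s\varphi$. Writing $\tr v(x)=v(x,0)$ for traces, it reads
\begin{equation}\label{eq:wagner}
\Delta W=0\ \text{ in }H,\qquad g:=g_0-s+\tr{\partial_zW}\geq0,\qquad \tr W\geq0,\qquad g\,\tr W=0 .
\end{equation}
For each $s\geq0$ this is a thin obstacle problem, and it has a unique solution of finite energy with integrable trace (Proposition \ref{prop:wagner}). The function $g$ is the predicted gap, and $\{g=0\}$ is the contact set.

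\subsection{Relation with earlier work and main results}

Von K\'arm\'an \cite{karman} took the contact set to be the intersection of the solid with the undisturbed liquid. Wagner's rule accounts for the rise of the surface and changes the answer at leading order. For a sphere of unit radius it gives the contact radius $\sqrt{3t}$ instead of $\sqrt{2t}$.

The model was later derived by matched asymptotic expansions, with separate regions for the bulk, the jet root and the jet \cite{cointe,how}. The expansion has been carried to second order \cite{oliver}; see \cite{kp} for a survey. The same theory describes the first instants of drop impact, where it agrees closely with experiments and simulations \cite{riboux,philippi}, and it continues to serve as a basis for more refined models \cite{moore,riboux26}. Formal computations also predict that the jets receive half of the energy \cite{scolan}.

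These derivations postulate the structure of the flow and do not estimate the error. The closest rigorous work known to us concerns the planar wedge, where self-similarity reduces the problem to an integral equation \cite{dobro}. Fraenkel and McLeod \cite{fm} report an existence theory for that flow and describe its limit as the wedge becomes flat; see also \cite{fk}. The Cauchy theory for water waves with contact points, for instance \cite{poyferre,mingwang}, concerns regular data and does not cover the instant of impact. We know of no proof of Wagner's rule for a flow which is not self-similar.

The difficulty comes from the jets. Their energy is not small, so the energy distance to Wagner's solution does not tend to zero, and the condition $\varphi=0$ fails badly on their surface. We replace this condition by two exact inequalities:
\[
\varphi\geq0\quad\text{on the free surface},\qquad \partial_t\Phi\leq0\quad\text{in the liquid}.
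\]
Together they prevent the vacuum from reaching points where $\varphi$ has become appreciably negative. This gives the condition $g\,\tr W=0$, and the jets never have to be described. Our first result covers general shapes.

\begin{theorem}\label{th:main}
Let $T>0$. Assume \textup{(G1)--(G2)}, and for each $\eps$ consider any impact flow on $[0,\eps T]$, with potential $\varphi^\eps$ and pressure $p^\eps$. Let $(W,g)$ solve \eqref{eq:wagner}. Then for every compact set $K\subset H$ and every $\xi\in C_c^\infty(\R^n)$,
\begin{equation}\label{eq:error}
\sup_{s\in[0,T]}\left(\sup_{X\in K}\Big|\int_0^s\varphi^\eps(\eps s',X)\ed s'+W(s,X)\Big|+\Big|\int_{\R^n}(g^\eps-g)(s,x)\,\xi(x)\ed x\Big|\right)
\end{equation}
tends to zero with $\eps$. Moreover $\varphi^\eps(\eps s,\cdot)\to-\partial_sW(s,\cdot)$ in $C^\infty_{\rm loc}(H)$ for all but countably many $s\in(0,T)$, and $\eps p^\eps(\eps s,X)\to\partial_s^2W$ in the sense of distributions on $(0,T)\times H$.
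\end{theorem}

Proposition \ref{prop:error} gives an explicit bound for \eqref{eq:error}. We apply it to a single flow at small times. We call a configuration \emph{blunt} if there is a function $b:\R^n\to[0,\infty]$ such that
\[
b(x)=\tfrac12Ax\cdot x+O(|x|^3)\quad\text{as }x\to0,\qquad \inf_{|x|\geq r}b>0\quad\text{for all }r>0,
\]
with $A$ symmetric positive definite, and such that $b$ is the initial gap. For water entry this means $f=b$. For drop impact it means $\Omega_0\subset\{z<-b(x)\}$, with equality near the origin.

\begin{theorem}\label{th:blunt}
Consider any impact flow in a blunt configuration, and let $(W,g)$ solve \eqref{eq:wagner} with $g_0=\frac12Ax\cdot x$. Let $h(t,x)$ be the measure of the set of $z\in(-\sqrt t,f(x))$ such that $(x,z)\notin\Omega_t$. There is $\theta>0$, depending only on $d$, such that for $K$ and $\xi$ as above and all small $t$,
\[
\sup_{X\in K}\Big|\frac{\varphi(t,\sqrt t\,X)}{\sqrt t}+\partial_sW(1,X)\Big|
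+\Big|\int_{\R^n}\Big(\frac{h(t,\sqrt t\,x)}{t}-g(1,x)\Big)\xi(x)\ed x\Big|\leq Ct^\theta .
\]
The constant $C$ depends only on the configuration, $K$ and $\xi$. If $A$ is the identity, then $g(1,x)=0$ exactly when $|x|^2\leq 2d/(d-1)$. In this sense the contact radius is $2\sqrt t$ for $d=2$ and $\sqrt{3t}$ for $d=3$.
\end{theorem}

For a drop we also obtain the global balance of momentum and energy. We split the liquid according to the sign of $\varphi$ and set
\[
E_\pm(t)=\frac12\int_{\Omega_t\cap\{\pm\varphi>0\}}|\nabla\varphi|^2 .
\]

\begin{theorem}\label{th:drop}
Consider any impact flow of a blunt drop, and let $I_*=\int_{\R^n}\tr{\partial_sW}(1,x)\ed x$. Then $I_*>0$, and as $t\to0$,
\[
I(t)\sim I_*t^{d/2},\qquad E_-(t)\sim\tfrac12I_*t^{d/2},\qquad |\Omega_t\cap\{\varphi>0\}|=O(t^{(d+1)/2}).
\]
If $A$ is the identity, then $I_*=2\pi$ for $d=2$ and $I_*=4\sqrt3$ for $d=3$. If the flow conserves energy, then also
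\[
E_+(t)\sim\tfrac12I_*t^{d/2},\qquad \liminf_{t\to0}\ t^{1/4}\sup_{\Omega_t}|\nabla\Phi|>0 .
\]
In particular, a blunt drop has no energy-conserving impact flow with bounded velocity.
\end{theorem}

\begin{remark}
The theorems apply to every impact flow, but they do not assert that one exists. To our knowledge, existence after a blunt impact is an open problem, and we do not solve it. The convergence of the gap is strong in $L^1$ on the contact set, because $g^\eps$ is nonnegative and locally bounded. Outside the contact set we prove only weak convergence. The exponent $\theta$ is small, and we have not tried to optimize it.
\end{remark}

\section{Monotonicity of the potential}

In this section we fix an impact flow and establish the two inequalities announced above. No small parameter is involved. The first one is Bernoulli's law in Lagrangian form, followed by the Hopf--Lax bound on the action.

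\begin{lemma}\label{lem:action}
Let $(t,X)\in\Sigma$ with $t>0$, and let $Y$ be the curve in Definition \ref{def:flow}\textup{(iii)}. Then
\[
\Phi(t,X)\geq Y(0)\cdot e,\qquad
\varphi(t,X)=\frac12\int_0^t|\dot Y-e|^2\ed\tau\geq\frac{|X-te-Y(0)|^2}{2t}.
\]
In particular $\varphi\geq0$ on $\overline\Sigma\cap\{t>0\}$.
\end{lemma}

\begin{proof}
By continuity, $p=0$ on $\overline\Sigma\cap\{t>0\}$. Hence
\[
\frac{\mathrm d}{\mathrm d\tau}\Phi(\tau,Y(\tau))=\partial_t\Phi+|\nabla\Phi|^2=\tfrac12|\dot Y|^2,
\]
and $\Phi(t,X)=Y(0)\cdot e+\frac12\int_0^t|\dot Y|^2$. Subtracting $z-t/2$ gives the formula for $\varphi$. The lower bound follows from the Cauchy--Schwarz inequality.
\end{proof}

For $t>0$, let $O_t$ be the set of $X\in\overline D$ such that $(t,X)\in\overline Q\setminus\overline\Sigma$. It consists of $\Omega_t$ and the wetted part of the solid. Given $X\in O_t$, choose a neighbourhood $J\times U$ of $(t,X)$ in $(0,t_*]\times\R^d$ which avoids $\Sigma$, with $J$ an interval and $U\cap D$ connected. The set $J\times(U\cap D)$ meets $Q$ but not its relative boundary, so it is contained in $Q$. Thus $O_t$ is relatively open in $\overline D$. Applying \eqref{eq:mass} between two times of $J$ and using a partition of unity, we obtain
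\begin{equation}\label{eq:neumann}
\int_D\nabla\Phi(t)\cdot\nabla\zeta=0
\end{equation}
for every Lipschitz function $\zeta$ on $\overline D$ with compact support in $O_t$.

The second inequality comes from the maximum principle. For a flat wall the argument is the familiar one for the Taylor sign condition \cite{wu}. Along a curved solid the pressure may be negative, and we apply it to $\partial_t\Phi$ instead. Set
\[
K_t=H\quad\text{for water entry},\qquad K_t=(\Omega_0+te)\cap H\quad\text{for drop impact}.
\]

\begin{lemma}\label{lem:max}
For $t>0$ we have $\partial_t\Phi\leq0$ in $\Omega_t$, and $K_t\subset\Omega_t$. For drop impact we also have $p\geq0$ in $\Omega_t$ and $\varphi\leq0$ in $K_t$.
\end{lemma}

\begin{proof}
Fix $t>0$. Let $q=\partial_t\Phi$ for water entry, and $q=\partial_t\Phi+\frac12|\nabla\Phi|^2=-p$ for drop impact. The function $q$ is continuous on $\overline{\Omega_t}$. By (ii), it is nonpositive on $\overline{\Omega_t}\setminus O_t$, and its upper limit at infinity is nonpositive. Suppose that $\sup q>0$. Then the maximum points of $q$ form a nonempty compact subset of $O_t$.

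Near a point of $O_t$, the difference quotients of $\Phi$ in time satisfy \eqref{eq:neumann} and converge uniformly. By Caccioppoli's inequality, $\partial_t\Phi$ is locally in $H^1$ and satisfies \eqref{eq:neumann} too. For water entry, flatten $\partial D$ by $(x,z)\mapsto(x,z-f(x))$ and reflect evenly. Then $q$ solves a uniformly elliptic equation in divergence form. For drop impact, the even reflections of $\Phi$ and $\partial_t\Phi$ are harmonic, so $q$ is subharmonic. In both cases the strong maximum principle \cite[Theorem 8.19]{gt} shows that the set of maximum points is relatively open in $\overline D$. This is impossible, since $\overline D$ is connected and unbounded. Hence $q\leq0$.

For water entry, suppose that a point $X\in H$ leaves the liquid, and let $t>0$ be the first time at which $X\notin\Omega_t$. Then $(t,X)\in\Sigma$ and $\Phi(t,X)\leq\Phi(0,X)<0$. This contradicts Lemma \ref{lem:action}, because $Y(0)\cdot e=0$.

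For drop impact, let $X\in\Omega_0$. As long as $X+te$ stays in the liquid,
\[
\frac{\mathrm d}{\mathrm dt}\varphi(t,X+te)=\partial_t\Phi+\partial_z\Phi-\frac12=-p-\frac12|\nabla\varphi|^2\leq0,
\]
so that $\varphi(t,X+te)\leq0$. If this point met $\Sigma$ before reaching the wall, Lemma \ref{lem:action} would give $\varphi\geq|X-Y(0)|^2/(2t)>0$ at the first such time. Hence it does not.
\end{proof}

From now on we work with the negative part of the potential, extended by zero to the vacuum:
\[
w(t,\cdot)=\varphi_-(t,\cdot)\ \text{ on }O_t,\qquad w(t,\cdot)=0\ \text{ on }\overline D\setminus O_t .
\]
By Lemma \ref{lem:action}, $w(t,\cdot)$ is continuous across the free surface. It is therefore locally Lipschitz on $\overline D$, and
\[
\int_D|\nabla w|^2=2E_-\leq2E .
\]
This allows us to use functional inequalities on a fixed domain, whatever the shape of $\Omega_t$.

\begin{lemma}\label{lem:w}
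For $0<\tau\leq t$ and $X\in D$,
\begin{equation}\label{eq:monotone}
w(\tau,X)\leq w(t,X)+\tfrac12(t-\tau).
\end{equation}
For every compactly supported Lipschitz function $\zeta\geq0$,
\begin{equation}\label{eq:sub}
\int_D\nabla w\cdot\nabla\zeta\leq\int_{\R^n}\zeta(x,f(x))\ed x,\qquad
\int_D\nabla w\cdot\nabla(\zeta w)=\int_{\R^n}(\zeta w)(x,f(x))\ed x .
\end{equation}
\end{lemma}

\begin{proof}
To prove \eqref{eq:monotone} we may assume that $w(\tau,X)>\frac12(t-\tau)$. By Lemma \ref{lem:max}, $\partial_t\varphi\leq\frac12$ in the liquid. So $\varphi(\cdot,X)$ stays negative on $[\tau,t]$, up to and including any first exit of $X$ from the liquid. Lemma \ref{lem:action} rules out such an exit, and \eqref{eq:monotone} follows.

On $\{w>0\}$ we have $\nabla w=e-\nabla\Phi$. For $\psi$ Lipschitz with compact support in this set, \eqref{eq:neumann} gives
\[
\int_D\nabla w\cdot\nabla\psi=\int_D\partial_z\psi=\int_{\R^n}\psi(x,f(x))\ed x .
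\]
Take $\psi=\zeta\min(1,(w/a-1)_+)$, drop the nonnegative term containing $|\nabla w|^2$, and let $a\to0^+$. This proves the inequality in \eqref{eq:sub}. The choice $\psi=\zeta(w-a)_+$ gives the equality.
\end{proof}

\section{The limit problem}

This section contains the facts about \eqref{eq:wagner} that we need. They are essentially classical, and we prove them in the function space which matches our a priori bounds. Let $\HH$ be the space of $v\in H^1_{\rm loc}(\overline H)$ such that
\[
\|v\|_\HH=\|\nabla v\|_{L^2(H)}+\|\tr v\|_{L^1(\R^n)}<\infty .
\]
We fix a smooth function $\eta_1:\R^d\to[0,1]$, supported in $B_1$ and equal to one on $B_{1/2}$, and we set $\eta_R=\eta_1(\cdot/R)$. We write $\Lambda=(-\Delta_x)^{1/2}$.

\begin{lemma}\label{lem:poincare}
Let $v\in\HH$. For every measurable set $F\subset\R^n$, every $L>0$ and every $R\geq1$,
\begin{gather}
\int_F|\tr v|\leq C(L|F|)^{1/2}\|\nabla v\|_{L^2}+\frac{|F|}{L^n}\|\tr v\|_{L^1},\label{eq:poincare}\\
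\|\tr v\|_{H^{1/2}(\R^n)}+R^{-1}\|v\|_{L^2(H\cap B_R)}\leq C\|v\|_\HH ,\label{eq:trace}
\end{gather}
where $C$ depends only on $d$. In particular $v\nabla\eta_R$ tends weakly to zero in $L^2(H)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Tile $\R^n$ by cubes $P$ of side $L$, and let $v_P$ be the mean of $\tr v$ on $P$. The Poincar\'e and trace inequalities give
\[
L\int_P|\tr v-v_P|^2+\int_{P\times(-L,0)}|v-v_P|^2\leq CL^2\int_{P\times(-L,0)}|\nabla v|^2 .
\]
Moreover $\sum_P|v_P|\leq L^{-n}\|\tr v\|_{L^1}$. Summing over $P$ and using the Cauchy--Schwarz inequality proves \eqref{eq:poincare}. The choice $L=1$ bounds $\|\tr v\|_{L^2}$, and the trace theorem bounds the $\dot H^{1/2}$ seminorm. A single cube with $L=2R$ gives the remaining bound in \eqref{eq:trace}. Finally, $v\nabla\eta_R$ is bounded in $L^2$ and vanishes on $B_{R/2}$.
\end{proof}

\begin{proposition}\label{prop:wagner}
Let $g_0\geq0$ be continuous and tend to $+\infty$ at infinity. For each $s\geq0$ there is a unique pair $(W,g)\in\HH\times L^\infty_{\rm loc}(\R^n)$ such that $\tr W\geq0$, $g\geq0$, $g\,\tr W=0$, and
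\begin{equation}\label{eq:weak}
\int_H\nabla W\cdot\nabla\zeta=\int_{\R^n}(g-g_0+s)\,\tr\zeta
\end{equation}
for all $\zeta\in H^1(H)$ with bounded support. Moreover $g\leq g_0$, and $\|W\|_\HH$ is bounded for $s$ in bounded sets.
\end{proposition}

\begin{proof}
We minimize
\[
\mathcal J(V)=\frac12\int_H|\nabla V|^2+\int_{\R^n}(g_0-s)\tr V
\]
over the nonnegative $V\in\HH$. For some ball $F$ we have $g_0-s\geq1-(1+s)\mathbf 1_F$. Applying \eqref{eq:poincare} with $L$ large gives
\[
\mathcal J(V)\geq\tfrac14\|\nabla V\|_{L^2}^2+\tfrac12\|\tr V\|_{L^1}-C .
\]
By local compactness of the trace and Fatou's lemma, a minimizer $W$ exists. Its norm is bounded because $\mathcal J(W)\leq\mathcal J(0)=0$.

Let $\zeta\geq0$ be smooth with compact support. Compare $W$ with $W+a\zeta$ and with $(W-a\zeta)_+$, and let $a\to0^+$. This gives
\[
0\leq\int_H\nabla W\cdot\nabla\zeta+\int_{\R^n}(g_0-s)\tr\zeta\leq\int_{\{\tr W=0\}}(g_0-s)\tr\zeta .
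\]
Hence \eqref{eq:weak} holds for some $g$ with $0\leq g\leq g_0\mathbf 1_{\{\tr W=0\}}$.

Given two solutions, test the difference of their equations with $\eta_R(W_1-W_2)$. The right-hand side is nonpositive, since $(g_1-g_2)(\tr W_1-\tr W_2)\leq0$. Letting $R\to\infty$ and using Lemma \ref{lem:poincare}, we find that $W_1-W_2$ is constant. Its trace is integrable, so it vanishes, and then $g_1=g_2$.
\end{proof}

\begin{proposition}\label{prop:explicit}
Let $g_0=|x|^2/2$, $\kappa=2d/n$ and $\lambda=\sqrt\pi\,\Gamma(d/2)/\Gamma(n/2)$. Then $W(s,\cdot)$ is the Poisson extension of
\[
\tr W(s,x)=\frac{2}{3\kappa\lambda}\,(\kappa s-|x|^2)_+^{3/2},
\]
and $g(s,x)=0$ if and only if $|x|^2\leq\kappa s$.
\end{proposition}

\begin{proof}
Define $W$ by this formula. For $s>0$ its trace is $C^{1,1/2}$ with compact support, so $W\in\HH$ and $g=g_0-s+\Lambda\tr W$ is continuous. We use the identity \cite{dyda}
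\[
\Lambda(1-|x|^2)_+^{3/2}=\frac{3\lambda}{2}\Big(1-\frac dn|x|^2\Big)\qquad\text{for }|x|<1 .
\]
After scaling, it shows that $g=0$ for $|x|^2\leq\kappa s$. For $\kappa s<|x|^2$, the quantity $\Lambda\tr W(s,x)$ is a negative multiple of $\int\tr W(s,y)|x-y|^{-d}\ed y$, and so it is nonincreasing in $s$. Thus $g(s,x)$ decreases strictly until it vanishes at $s=|x|^2/\kappa$, and it is positive before that time. We conclude by uniqueness.
\end{proof}

\section{Relative energy}\label{sec:energy}

In this section we show that the relative energy is of order one on the time scale $\eps$. The inequality $E\leq I$ does not give this directly, because the impulse is unknown. We estimate the impulse through
\[
m(t)=\int_{\R^n}\tr w(t,x)\ed x .
\]
Here and in Section \ref{sec:convergence} we assume (G1)--(G2), take $\eps$ small, and drop the index $\eps$ from the flow. Constants may depend on $d$, $T$ and the family of configurations, but not on $\eps$ or on the flow.

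We compare the liquid with its free flight. Let $\chi_t$ and $\chi^0_t$ be the indicator functions of $\Omega_t$ and $\Omega_0+te$. Subtracting from \eqref{eq:mass} the corresponding identity for $\chi^0$ gives
\begin{equation}\label{eq:relmass}
\int(\chi_t-\chi_t^0)\zeta(t)=\int_0^t\!\!\int(\chi_\tau-\chi^0_\tau)(\partial_\tau+\partial_z)\zeta+\int_0^t\!\!\int_{\Omega_\tau}\nabla\varphi\cdot\nabla\zeta .
\end{equation}

\begin{proposition}\label{prop:energy}
In both configurations,
\[
\int_0^T\big(E(\eps s)+m(\eps s)\big)\ed s\leq C .
\]
For drop impact, $E(t)+m(t)\leq C$ for every $t\leq\eps T$.
\end{proposition}

\begin{proof}[Proof for drop impact]
Fix $t\leq\eps T$ and let $S=\Omega_t\setminus K_t$. By Lemma \ref{lem:max} and conservation of volume,
\begin{equation}\label{eq:volume}
\Omega_t\cap\{\varphi>0\}\subset S,\qquad |S|=|\Omega_0\cap\{z\geq-t\}|\leq\eps T|B'_{R_T}| .
\end{equation}
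Since $\Omega_t$ has finite volume, $\nabla w$ is integrable and $m=\int_H\partial_zw$ is finite. Therefore
\begin{equation}\label{eq:Im}
|I-m|=\Big|\int_{\Omega_t\cap\{\varphi>0\}}\partial_z\varphi\Big|\leq C(\eps E)^{1/2}.
\end{equation}

For $M>T$, let $F_M$ be the set of $x$ for which the vertical section of $S$ has measure at least $(M-T)\eps$. Suppose that $x\notin B'_{R_M}\cup F_M$. The segment $\{x\}\times(-(M-T)\eps,0)$ does not meet $K_t$ and is not contained in $S$. It therefore contains a point of vacuum, where $w=0$, and so $\tr w(x)\leq\int\mathbf 1_S|\partial_zw|\ed z$. By \eqref{eq:volume},
\begin{equation}\label{eq:tail}
|F_M|\leq\frac{C}{M-T},\qquad \int_{\R^n\setminus(B'_{R_M}\cup F_M)}\tr w\leq C(\eps E)^{1/2},
\end{equation}
with $C$ independent of $M$.

Now take $M=T+1$ and apply \eqref{eq:poincare} to $F=B'_{R_M}\cup F_M$, with $L^n=2|F|$. We obtain $m\leq CE^{1/2}$. Then $E\leq I$ and \eqref{eq:Im} give $E\leq CE^{1/2}$, which proves the claim.
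\end{proof}

For water entry the layer $\Omega_t\setminus K_t$ may have infinite volume, and a different argument is needed.

\begin{proof}[Proof for water entry]
Let $\Omega_t^+=\Omega_t\cap\{z>0\}$ and $\mathcal E=\int_0^TE(\eps s)\ed s$. By (iv), $\mathcal E$ is finite and $m$ is bounded.

\smallskip\noindent\textbf{Step 1: Momentum of the surface layer.}
We use \eqref{eq:relmass} with
\[
\zeta(\tau,X)=(z_+-\tau)\,\eta_R(X-\tau e).
\]
The function $\chi_\tau-\chi_\tau^0$ vanishes in $H$. It is nonpositive for $0<z<\tau$ and nonnegative for $z>\tau$. So the left-hand side of \eqref{eq:relmass} is nonnegative. The first term on the right vanishes, since $(\partial_\tau+\partial_z)\zeta=0$ for $z>0$.

The terms containing $\nabla\eta_R$ disappear as $R\to\infty$. In $\Omega_\tau^+$ this follows by dominated convergence, because $\nabla\varphi$ is integrable there and $|z-\tau|\,|\nabla\eta_R(X-\tau e)|\leq C$. In $H$, an integration by parts and \eqref{eq:far} show that they are $O(1/R)$. Hence
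\[
\int_0^t\!\!\int_{\Omega^+_\tau}\partial_z\varphi\geq0 .
\]
Since $E\leq I=-\int\tr\varphi-\int_{\Omega_t^+}\partial_z\varphi$ and $-\tr\varphi\leq\tr w$, we deduce that
\begin{equation}\label{eq:Em}
\mathcal E\leq\int_0^Tm(\eps s)\ed s .
\end{equation}

\smallskip\noindent\textbf{Step 2: Comparison of horizontal planes.}
Fix $M\geq2T$ and $t\leq\eps T$, and set $m_M=\int_{B'_{R_M}}\tr w$. In the rest of this proof $C_M$ may depend on $M$, while $C$ does not.

For $a\in(t,M\eps)$, use the inequality in \eqref{eq:sub} with $\zeta=(a-z_+)_+\eta_R$. The terms containing $\nabla\eta_R$ vanish in the limit as in Step 1, and we are left with
\[
m-\int_{\R^n}w\big(x,\min(a,f(x))\big)\ed x=-\int_{D\cap\{0<z<a\}}\partial_zw\leq\int_{\R^n}(a-f)_+\leq C_M\eps .
\]
In the integral on the left, the ball $B'_{R_M}$ contributes at most $m_M+C_M(\eps E)^{1/2}$, as one sees by integrating $\partial_zw$ from $z=0$. Outside this ball $f>a$. Averaging over $a$ in $(t,M\eps)$, an interval of length at least $M\eps/2$, we obtain
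\begin{equation}\label{eq:planes}
m\leq m_M+C_M\big((\eps E)^{1/2}+\eps\big)+\frac{2}{M\eps}\int_{D\cap\{z>t\}}w .
\end{equation}

\smallskip\noindent\textbf{Step 3: Liquid above the undisturbed level.}
Extend $w(t,\cdot)$ to the solid by reflection:
\[
\tilde w(x,z)=w\big(t,x,f(x)-|z-f(x)|\big).
\]
Since $f$ is uniformly Lipschitz, $\|\nabla\tilde w\|_{L^2(\R^d)}\leq CE^{1/2}$. By \eqref{eq:far}, $\tilde w=O(|X|^{-n})$, so that $\tilde w\nabla\eta_R\to0$ in $L^2$. We use \eqref{eq:relmass} with $\zeta(\tau,X)=(\eta_R\tilde w)(X+(t-\tau)e)$ and let $R\to\infty$. As $w$ vanishes in the vacuum, this yields
\[
\int_{D\cap\{z>t\}}w-\int_{\{f<z<t\}}\tilde w\leq\|\nabla\tilde w\|_{L^2}\int_0^t\big(2E(\tau)\big)^{1/2}\ed\tau\leq C\eps(E\mathcal E)^{1/2}.
\]
The set $\{f<z<t\}$ lies in $B'_{R_M}\times(0,\eps T)$. The integral of $\tilde w$ over it is therefore at most $\eps T(m_M+C_M(\eps E)^{1/2})$. Inserting these bounds in \eqref{eq:planes} gives
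\[
m\leq2m_M+C_M\big((\eps E)^{1/2}+\eps\big)+\frac CM(E\mathcal E)^{1/2}.
\]

\smallskip\noindent\textbf{Step 4: Absorption.}
By \eqref{eq:poincare} with $L$ large, $2m_M\leq\frac12m+C_ME^{1/2}$. We absorb $\frac12m$, integrate in time and use \eqref{eq:Em}:
\[
\mathcal E\leq\int_0^Tm(\eps s)\ed s\leq C_M(1+\mathcal E^{1/2})+\frac CM\mathcal E .
\]
Choosing $M$ large completes the proof.
\end{proof}

\section{Convergence for small deadrise angles}\label{sec:convergence}

In this section we prove Theorem \ref{th:main}. The counterpart of the displacement potential for the exact flow is
\[
W^\eps(s,X)=\int_0^sw(\eps s',X)\ed s' .
\]
The same integration in time turns the Hele-Shaw problem into an obstacle problem \cite{ej}. By Proposition \ref{prop:energy}, $\|W^\eps(s)\|_\HH\leq C$ for $s\leq T$. We first show that $(W^\eps,g^\eps)$ solves \eqref{eq:wagner} up to a small error, and then we prove a stability estimate.

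Let $\rho\geq1$. For drop impact, we assume that $\Omega_0$ and $\{z<-\eps g_0^\eps\}$ coincide in $B_{6\rho}$. We set
\begin{equation}\label{eq:omega}
\begin{gathered}
\delta=\sup_{B'_{6\rho}}|g_0^\eps-g_0|,\qquad G=1+T+\sup_{B'_{6\rho}}(g_0+g_0^\eps),\\
\omega=\frac1\rho+\delta+G^2\rho^d\eps^\beta,\qquad \beta=\frac1{4d+6},
\end{gathered}
\end{equation}
and we assume that $\omega\leq\frac12$. In particular $\eps G\leq\omega\leq\frac12$.

\begin{lemma}\label{lem:consistency}
Let $s\leq T$. Then $0\leq g^\eps\leq G$ in $B'_{4\rho}$, and for every $\zeta\in C^2(\overline H)$ supported in $B_{4\rho}$,
\begin{align}
\Big|\int_H\nabla W^\eps\cdot\nabla\zeta-\int_{\R^n}(g^\eps-g_0^\eps+s)\tr\zeta\Big|&\leq C\eps^{1/2}G^2\rho^d\|\zeta\|_{C^2},\label{eq:consistency}\\
\int_{B'_{4\rho}}g^\eps\,\tr{W}^\eps&\leq C\eps^{1/2}G^2\rho^d .\label{eq:complementarity}
\end{align}
\end{lemma}

\begin{proof}
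Let $t=\eps s$, and consider the slab $Z=B'_{4\rho}\times[-\eps G,\eps G]$, whose volume is $C\eps G\rho^n$. For every $\tau\leq\eps T$, the points of $B_{5\rho}$ lying below $Z$ belong to both $K_\tau$ and $\Omega_0+\tau e$. The points lying above $Z$ belong to neither $D$ nor $\Omega_0+\tau e$. Since $K_t\subset\Omega_t$, we find in both configurations, for $x\in B'_{4\rho}$,
\begin{equation}\label{eq:column}
0\leq g^\eps\leq g_0^\eps,\qquad \int_{-\eps G}^{\eps G}(\chi_t-\chi_t^0)\ed z=\eps\,(g_0^\eps-s-g^\eps).
\end{equation}

Normalize $\|\zeta\|_{C^2}=1$ and extend $\zeta$ evenly in $z$. We apply \eqref{eq:relmass} to $\zeta(X+(t-\tau)e)$ and divide by $\eps$. Only $Z$ contributes to the left-hand side, and $|\zeta-\tr\zeta|\leq\eps G$ there. By \eqref{eq:column},
\[
\int_{\R^n}(g_0^\eps-s-g^\eps)\tr\zeta+O(\eps G^2\rho^n)
=\int_0^s\!\!\int_{\Omega_{\eps s'}}\nabla\varphi(\eps s',X)\cdot\nabla\zeta\big(X+\eps(s-s')e\big)\ed X\ed s' .
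\]
We simplify the right-hand side using Proposition \ref{prop:energy}. The slab $Z$, which contains the jets, contributes $O(|Z|^{1/2})$. Below $Z$ the shifted point stays in $H$, so removing the shift costs $O(\eps\rho^{d/2})$.

Still below $Z$, we write $\varphi=\varphi_+-w$. These points have been in the liquid since $t=0$, so Lemma \ref{lem:max} gives $0\leq\varphi_+\leq\eps T/2$. After an integration by parts, $\varphi_+$ therefore contributes $O(\eps\rho^d)$. Finally, extending the integral of $\nabla w\cdot\nabla\zeta$ to all of $H$ costs another $O(|Z|^{1/2})$. What remains is $-\int_H\nabla W^\eps\cdot\nabla\zeta$, and \eqref{eq:consistency} follows.

If $x\in B'_{4\rho}$ and $g^\eps(s,x)>0$, there is a point $(x,z_0)\in Z\cap D$ which is not in $\Omega_t$. By \eqref{eq:monotone}, $w(\tau,x,z_0)\leq\eps T/2$ at all earlier times $\tau$. Hence
\[
\tr{W}^\eps(s,x)\leq\frac{\eps T^2}{2}+\int_0^s\!\!\int_{-\eps G}^{f(x)}|\partial_zw(\eps s',x,z)|\ed z\ed s' .
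\]
Multiplying by $g^\eps\leq G$ and integrating over $B'_{4\rho}$ gives the bound $CG(\eps\rho^n+|Z|^{1/2})$. This proves \eqref{eq:complementarity}.
\end{proof}

\begin{proposition}\label{prop:error}
Given $K$ and $\xi$, there are $C$ and $\omega_0>0$ such that the quantity \eqref{eq:error} is at most $C\omega^{1/4}$ whenever $\omega\leq\omega_0$. The constants do not depend on $\rho$.
\end{proposition}

\begin{proof}
Fix $s\leq T$, and set $V=W^\eps(s)-W(s)$ and $v=\tr V$. By Propositions \ref{prop:wagner} and \ref{prop:energy} and by \eqref{eq:trace},
\begin{equation}\label{eq:bounds}
\|\nabla V\|_{L^2}+\|v\|_{L^1}+\|v\|_{H^{1/2}}\leq C .
\end{equation}
The error in \eqref{eq:consistency} is small only for smooth test functions. We therefore test with a localized and regularized version of $v$.

\smallskip\noindent\textbf{Step 1: Test functions with unbounded support.}
Suppose that $\zeta\in C^2(\overline H)$ satisfies
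\begin{equation}\label{eq:admissible}
\operatorname{supp}\tr\zeta\subset B'_\rho,\qquad\|\tr\zeta\|_{L^1}\leq C,\qquad |\zeta|+|X|\,|\nabla\zeta|\leq C|X|^{-n}\ \text{ for }|X|\geq2\rho .
\end{equation}
Then $\|\nabla((1-\eta_{4\rho})\zeta)\|_{L^2}\leq C\rho^{-d/2}\leq C/\rho$. Applying \eqref{eq:weak} and \eqref{eq:consistency} to $\eta_{4\rho}\zeta$ and subtracting, we get
\begin{equation}\label{eq:difference}
\Big|\int_H\nabla V\cdot\nabla\zeta-\int_{\R^n}(g^\eps-g)\tr\zeta\Big|\leq C\Big(\frac1\rho+\delta+\eps^{1/2}G^2\rho^d\|\zeta\|_{C^2}\Big).
\end{equation}
The Poisson extension of any $\psi\in C_c^\infty(B'_\rho)$ with $\|\psi\|_{L^1}\leq C$ satisfies \eqref{eq:admissible}. For this choice the first integral in \eqref{eq:difference} equals $\int v\Lambda\psi$. The integration by parts is justified by the last assertion of Lemma \ref{lem:poincare}.

\smallskip\noindent\textbf{Step 2: Energy estimate for the trace.}
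Let $\eta=\eta_\rho(\cdot,0)$ and $\ell=\eps^{2\beta}$, and let $\zeta$ be the Poisson extension of
\[
\psi=\eta\,e^{-\ell\Lambda}(\eta v).
\]
The operator $e^{-\ell\Lambda}$ is the convolution with a probability density, so $\|\psi\|_{L^1}\leq C$. Since $\widehat{\eta v}$ is bounded and $\int(1+|k|)^2|\hat\eta|\leq C$, we have
\[
\|\zeta\|_{C^2}\leq C\int(1+|k|)^2|\hat\psi|\ed k\leq C\int(1+|k|)^2e^{-\ell|k|}\ed k\leq C\ell^{-d-1}.
\]
Our choice of $\beta$ gives $\eps^{1/2}\ell^{-d-1}=\ell^{1/2}=\eps^\beta$. The right-hand side of \eqref{eq:difference} is thus at most $C\omega$.

The sign conditions and $g\,\tr W=0$ imply that $(g^\eps-g)v\leq g^\eps\tr{W}^\eps$. Also, by \eqref{eq:bounds},
\[
\|(e^{-\ell\Lambda}-1)(\eta v)\|_{L^2}\leq\ell^{1/2}\|\eta v\|_{H^{1/2}}\leq C\ell^{1/2}.
\]
Together with \eqref{eq:complementarity}, these two facts give
\[
\int(g^\eps-g)\psi\leq\int\eta^2g^\eps\tr{W}^\eps+CG\rho^{n/2}\ell^{1/2}\leq C\omega .
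\]
Hence $\int v\Lambda\psi\leq C\omega$. The commutator $[\Lambda,\eta]$ has norm at most $C\int|k||\hat\eta|\leq C/\rho$ on $L^2$. Moving $\eta$ across $\Lambda$, we conclude that
\begin{equation}\label{eq:fourier}
\int|k|\,e^{-\ell|k|}\,|\widehat{\eta v}(k)|^2\ed k\leq C\omega .
\end{equation}

We now split $\int|\widehat{\eta v}|^2$ into three ranges. The range $|k|\leq\omega^{1/2}$ contributes at most $C\omega^{n/2}$, by the $L^1$ bound in \eqref{eq:bounds}. The range $\omega^{1/2}\leq|k|\leq1/\ell$ contributes at most $C\omega^{1/2}$, by \eqref{eq:fourier}. The range $|k|\geq1/\ell$ contributes at most $C\ell$, by the $H^{1/2}$ bound. Therefore
\[
\|v\|_{L^2(B'_{\rho/2})}\leq C\omega^{1/4}.
\]
Using the $L^1$ bound outside $B'_{\rho/2}$, we obtain
\begin{equation}\label{eq:vsmall}
\int_{\R^n}|v|\,(1+|x|)^{-d}\ed x\leq C\omega^{1/4}.
\end{equation}

\smallskip\noindent\textbf{Step 3: The gap and the potential.}
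We take $\omega_0$ so small that $\operatorname{supp}\xi\subset B'_\rho$ and that a fixed compact neighbourhood $K'\subset H$ of $K$ lies in $B_\rho\cap\{z<-\eps G\}$. Since $|\Lambda\xi|\leq C(1+|x|)^{-d}$, Step 1 with $\psi=\xi$ and \eqref{eq:vsmall} give
\[
\Big|\int(g^\eps-g)\xi\Big|\leq C\omega^{1/4}.
\]

For $X_0\in K$, let $\mu$ be a smooth radial probability density of fixed radius, centred at $X_0$ and supported in $K'$. Let $\zeta$ be its Green potential in $H$, so that $-\Delta\zeta=\mu$ and $\tr\zeta=0$. By the method of images, $\zeta$ satisfies \eqref{eq:admissible}, $\|\zeta\|_{C^2}\leq C$, and $|\tr{\partial_z\zeta}|\leq C(1+|x|)^{-d}$. Moreover
\[
\int_H\nabla V\cdot\nabla\zeta=\int_HV\mu+\int_{\R^n}v\,\tr{\partial_z\zeta}.
\]
Thus \eqref{eq:difference} and \eqref{eq:vsmall} yield $|\int V\mu|\leq C\omega^{1/4}$.

On $K'$ we have $0\leq\varphi_+\leq\eps T/2$. So $V$ differs there by $O(\eps)$ from the harmonic function $-\int_0^s\varphi(\eps s',\cdot)\ed s'-W(s,\cdot)$. The mean value property gives the required bound at $X_0$.
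\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For fixed $\rho$, (G1)--(G2) imply that $\omega\to1/\rho$ as $\eps\to0$. Since $\rho$ is arbitrary, Proposition \ref{prop:error} shows that \eqref{eq:error} tends to zero.

Consider
\[
u^\eps(s,X)=z-\Phi(\eps s,X)=-\varphi(\eps s,X)+\frac{\eps s}{2}.
\]
On any given compact subset of $H$ and for small $\eps$, this function is harmonic in $X$. By Lemma \ref{lem:max} it is also nonnegative and nondecreasing in $s$. Its primitives $\int_0^su^\eps$ are convex in $s$ and converge to $W$. Hence $W$ is convex in $s$, and $u^\eps(s,X)\to\partial_sW(s,X)$ wherever this derivative exists.

The jump of $\partial_sW$ at a given $s$ is a nonnegative harmonic function of $X$, so it vanishes everywhere if it vanishes at one point. This happens for all but countably many $s$. For such $s$, Harnack's inequality upgrades the pointwise convergence to convergence in $C^\infty_{\rm loc}(H)$.

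Finally, $\eps p(\eps s,X)=\partial_su^\eps-\frac\eps2|\nabla\Phi|^2$, and the last term tends to zero in $L^1_{\rm loc}$ by Proposition \ref{prop:energy}.
\end{proof}

\section{Blunt impact}

We now deduce the small time results by magnifying a single flow near the point of first contact. If $\Phi$ is an impact flow in a blunt configuration, then
\[
\Phi^\eps(t,X)=\eps^{-1}\Phi(\eps t,\eps X)
\]
is an impact flow in the dilated configuration. This family satisfies (G1)--(G2) with
\[
g_0^\eps(x)=\eps^{-2}b(\eps x),\qquad g_0(x)=\tfrac12Ax\cdot x .
\]
We take $T=2$. The value $s=1$ corresponds to the time $t=\eps^2$ of the original flow. By the uniqueness in Proposition \ref{prop:wagner}, $W(s,X)=s^{3/2}W(1,X/\sqrt s)$. In particular $W$ is smooth on $(0,\infty)\times H$.

\begin{proof}[Proof of Theorem \ref{th:blunt}]
In \eqref{eq:omega} we choose $\rho=\eps^{-\alpha}$ with $\alpha=\beta/(d+5)$. This is allowed for the drop because $\eps\rho\to0$. Then $\delta\leq C\eps\rho^3$ and $G\leq C\rho^2$, so that $\omega\leq C\eps^\alpha$. By Proposition \ref{prop:error}, the quantity \eqref{eq:error} is $O(\eps^{\alpha/4})$. Since $g^\eps(1,x)=h(t,\sqrt t\,x)/t$, this proves the estimate on the gap.

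For the potential, the monotonicity of $u^\eps$ in $s$ gives, for $0<a<\frac12$,
\[
\frac1a\int_{1-a}^1u^\eps\ed s\leq u^\eps(1,\cdot)\leq\frac1a\int_1^{1+a}u^\eps\ed s .
\]
On $K$, both bounds equal $\partial_sW(1,\cdot)+O(a+\eps^{\alpha/4}/a)$. Taking $a=\eps^{\alpha/8}$ proves the estimate with $\theta=\alpha/16$. The last assertion of the theorem is Proposition \ref{prop:explicit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:drop}]
We work with the dilated flow at $s=1$. By Proposition \ref{prop:energy}, $w$ is bounded in $\HH$. By Theorem \ref{th:blunt}, it converges locally uniformly in $H$ to $\partial_sW(1,\cdot)$. Hence this limit belongs to $\HH$, and the traces converge in $L^2_{\rm loc}(\R^n)$. From \eqref{eq:tail} and from \eqref{eq:poincare} with $F=F_M$ and $L=1$, we get for large $M$
\[
\limsup_{\eps\to0}\int_{\R^n\setminus B'_{R_M}}\tr w\leq C(M-T)^{-1/2}.
\]
It follows that $m\to I_*$, and then $I\to I_*$ by \eqref{eq:Im}.

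By convexity in $s$, $\partial_sW(1,\cdot)\geq W(1,\cdot)\geq0$. If $I_*$ were zero, then $\tr W(1,\cdot)$ would vanish. Testing \eqref{eq:weak} with $\eta_RW$ would then give $W(1,\cdot)=0$, and so $g=g_0-1$. This is negative near the origin, which is impossible. Thus $I_*>0$.

If $A$ is the identity, Proposition \ref{prop:explicit} gives
\[
I_*=\frac1\lambda\int_{\R^n}(\kappa-|x|^2)_+^{1/2}\ed x=\frac{|B_1|\,\kappa^{d/2}}{2\lambda}.
\]
For $d=2$ we have $(\kappa,\lambda)=(4,1)$ and $I_*=2\pi$. For $d=3$ we have $(\kappa,\lambda)=(3,\pi/2)$ and $I_*=4\sqrt3$.

Next, take $\zeta=\eta_R$ in the equality in \eqref{eq:sub} and let $R\to\infty$. By Lemma \ref{lem:poincare} we obtain $2E_-=m$, so that $E_-\to I_*/2$. If energy is conserved, then $E_+=I-E_-\to I_*/2$ as well. By \eqref{eq:volume} this energy is carried by a set of volume $O(\eps)$. Hence $\sup|\nabla\varphi|^2\geq c/\eps$ for some $c>0$ and all small $\eps$.

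To return to the original flow, we multiply energies, impulses and volumes by $\eps^d=t^{d/2}$. Velocities are unchanged. This gives all the statements of the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{cointe} R.~Cointe and J.-L.~Armand, Hydrodynamic impact analysis of a cylinder, \emph{J. Offshore Mech. Arct. Eng.} 109 (1987), 237--243.

\bibitem{poyferre} T.~de Poyferr\'e, A priori estimates for water waves with emerging bottom, \emph{Arch. Ration. Mech. Anal.} 232 (2019), 763--812.

\bibitem{dobro} Z.~N.~Dobrovol'skaya, On some problems of similarity flow of fluid with a free surface, \emph{J. Fluid Mech.} 36 (1969), 805--829.

\bibitem{dyda} B.~Dyda, Fractional calculus for power functions and eigenvalues of the fractional Laplacian, \emph{Fract. Calc. Appl. Anal.} 15 (2012), 536--555.

\bibitem{ej} C.~M.~Elliott and V.~Janovsk\'y, A variational inequality approach to Hele-Shaw flow with a moving boundary, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 88 (1981), 93--107.

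\bibitem{fk} L.~E.~Fraenkel and G.~Keady, On the entry of a wedge into water: the thin wedge and an all-purpose boundary-layer equation, \emph{J. Engrg. Math.} 48 (2004), 219--252.

\bibitem{fm} L.~E.~Fraenkel and J.~B.~McLeod, Some results for the entry of a blunt wedge into water, \emph{Philos. Trans. Roy. Soc. London Ser. A} 355 (1997), 523--535.

\bibitem{gt} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{how} S.~D.~Howison, J.~R.~Ockendon and S.~K.~Wilson, Incompressible water-entry problems at small deadrise angles, \emph{J. Fluid Mech.} 222 (1991), 215--230.

\bibitem{korobkin} A.~A.~Korobkin, Formulation of penetration problem as a variational inequality, \emph{Dinamika Sploshnoi Sredy} 58 (1982), 73--79.

\bibitem{kp} A.~A.~Korobkin and V.~V.~Pukhnachov, Initial stage of water impact, \emph{Annu. Rev. Fluid Mech.} 20 (1988), 159--185.

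\bibitem{mingwang} M.~Ming and C.~Wang, Local well-posedness of the capillary-gravity water waves with acute contact angles, arXiv:2112.14001.

\bibitem{moore} M.~R.~Moore, Introducing pre-impact air-cushioning effects into the Wagner model of impact theory, arXiv:2101.01794.

\bibitem{oliver} J.~M.~Oliver, Second-order Wagner theory for two-dimensional water-entry problems at small deadrise angles, \emph{J. Fluid Mech.} 572 (2007), 59--85.

\bibitem{philippi} J.~Philippi, P.-Y.~Lagr\'ee and A.~Antkowiak, Drop impact on a solid surface: short-time self-similarity, \emph{J. Fluid Mech.} 795 (2016), 96--135.

\bibitem{riboux} G.~Riboux and J.~M.~Gordillo, Experiments of drops impacting a smooth solid surface: a model of the critical impact speed for drop splashing, \emph{Phys. Rev. Lett.} 113 (2014), 024507.

\bibitem{riboux26} G.~Riboux and J.~M.~Gordillo, Aerosol generation by the splashing of low viscosity drops impacting liquid layers, arXiv:2607.12594.

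\bibitem{scolan} Y.-M.~Scolan and A.~A.~Korobkin, Energy distribution from vertical impact of a three-dimensional solid body onto the flat free surface of an ideal fluid, \emph{J. Fluids Struct.} 17 (2003), 275--286.

\bibitem{karman} T.~von K\'arm\'an, The impact on seaplane floats during landing, NACA Technical Note 321, 1929.

\bibitem{wagner} H.~Wagner, \"Uber Sto\ss- und Gleitvorg\"ange an der Oberfl\"ache von Fl\"ussigkeiten, \emph{Z. Angew. Math. Mech.} 12 (1932), 193--215.

\bibitem{wu} S.~Wu, Well-posedness in Sobolev spaces of the full water wave problem in 3-D, \emph{J. Amer. Math. Soc.} 12 (1999), 445--495.

\end{thebibliography}

\end{document}
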